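\documentclass[10pt]{article}
\usepackage[british]{babel}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate,stmaryrd}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\nn}[1]{\left\llbracket #1\right\rrbracket}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tint}{{\textstyle\int}}

\begin{document}

\title{Stochastic Navier--Stokes equations with white noise invariant measure,\\ without hyperviscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct stationary solutions of the Landau--Lifshitz--Navier--Stokes equations on the torus in every dimension $d\geqslant2$, with no cut-off, no renormalisation and white noise as invariant measure. They are Markovian, probabilistically strong energy solutions, and they have infinitely many different laws. The same holds for any dissipation $(-\Delta)^\theta$ with $\theta\leqslant d/2$ and for the Euler equations. The known condition $\theta>d/2$ for the uniqueness of energy solutions is therefore sharp.
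\end{abstract}

\section{Introduction}

The subject of this paper is the stochastic Navier--Stokes equation
\begin{equation}\label{eq:ns}
\partial_tu=-\nu A^\theta u-u\cdot\nabla u-\nabla p+\sqrt{2\nu}\,A^{\theta/2}\xi,\qquad \operatorname{div}u=0,
\end{equation}
on $\R_+\times\T^d$, where $d\geqslant2$, $A=-\Delta$, $\nu,\theta\geqslant0$, and $\xi$ is a vector-valued space-time white noise. Noise and dissipation are balanced so that the \emph{energy measure} $\mu$, the law of a divergence-free white noise in space, is formally invariant. For $\theta=1$ this is the Landau--Lifshitz model of a fluid in thermal equilibrium, see~\cite{FNS}. For $\nu=0$ it is the Euler equation, whose formal equilibrium $\mu$ goes back to Lee~\cite{Lee} and Hopf~\cite{Hopf}.

The equation is understood when the dissipation is strong enough. For $d=2$ and $\theta>1$, Gubinelli and Jara~\cite{GJ} constructed stationary \emph{energy solutions}, a notion originating in~\cite{GoJ}. Gubinelli and Turra~\cite{GT} proved their uniqueness by the generator method of~\cite{GP}. Jin and Perkowski~\cite{JP} obtained existence and uniqueness for $\theta>d/2$ when $d\geqslant3$. The physical exponent $\theta=1$ is outside this range in every dimension, and the existence of a stationary solution for it is left open in~\cite{GT}.

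Later work has gone around this question. In~\cite{CK,KRYZ} the nonlinearity is cut off and multiplied by a coupling constant which vanishes as the cut-off is removed. The limit identified in~\cite{KRYZ} is a linear equation with a larger viscosity. For Burgers-type equations in the critical dimension, Gaussian limits at fixed coupling were obtained under a superdiffusive rescaling~\cite{CMT,CKM}. To our knowledge, no solution of the nonlinear equation~\eqref{eq:ns} with invariant measure $\mu$ was known for any $\theta\leqslant d/2$.

We settle existence and uniqueness in the whole range $\theta\leqslant d/2$. Theorem~\ref{thm:exist} gives a stationary Markov process with marginal $\mu$ which solves~\eqref{eq:ns} and is a function of the initial condition and of the noise. Its nonlinear term, integrated in time, is the limit of the mollified ones. This limit does not depend on the mollifier and needs no counterterm. The process also solves the martingale problem of~\cite{GT}, including the It\^o trick estimate. Theorem~\ref{thm:nonunique} shows that there are infinitely many such processes in law. Thus, for $\nu>0$,
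\[
\text{energy solutions exist for every }\theta\geqslant 0,\text{ and they are unique if and only if }\theta>d/2 .
\]
Moreover, every Galerkin approximation of~\eqref{eq:ns}, with any fixed cut-off, is followed as closely as we like by the low modes of an exact solution. So the equation without cut-off has a meaning, but it does not decide between the different cut-off models. We do not claim that our solutions are limits of the usual Galerkin approximations.

The idea is the following. Two high modes $p$ and $q=k-p$ act on a low mode $k$ through a coupling $g$ of size $|k|$. Suppose that the product of their amplitudes is damped at rate $\gamma$ and rotates with frequency $\Delta$. To second order, the pair then adds
\[
-\frac{g^2}{\gamma-\iota\Delta}
\]
to the linear part of the equation for the mode $k$. For $\Delta=0$ the sum over $p$ is an eddy viscosity proportional to $\sum_p|p|^{-2\theta}$. It diverges exactly when $\theta\leqslant d/2$, and this is the obstruction to the known constructions. For $|\Delta|\gg\gamma$ the same term is a shift of frequency. The divergence now means that \emph{any} shift can be produced, with negligible damping and noise. Hence an artificial rotation of one shell of modes can be replaced by the true nonlinearity together with an artificial rotation of the next shell. Iterating, we push the artificial term to infinity. Rotations preserve $\mu$, so every approximation is exactly stationary and the main estimates are Gaussian computations.

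Passing an error on to ever higher frequencies is the principle of Shnirelman's construction~\cite{Sh} and of convex integration~\cite{DLS}. Hofmanov\'a, Zhu and Zhu applied it to singular SPDEs, including supercritical ones~\cite{HZZ1,HZZ2}, without prescribing the law of the solution. Here nothing is added to the solution: we only change the phase velocities of the thermal fluctuations already present. Defining a product by convergence under all Fourier cut-offs follows Christ~\cite{Ch}. The frequency shift is computed by a classical normal form argument, as in~\cite{Shatah,BIT}. The method does not apply to the more regular enstrophy measure of~\cite{AC}.

\paragraph*{Plan of the paper} Section~\ref{s:gal} introduces Galerkin approximations with dispersion and states the inductive step. In Section~\ref{s:cyl} we formulate the martingale problem and construct solutions. Non-uniqueness is proved in Section~\ref{s:nonu}. The inductive step is carried out in Section~\ref{s:pairs}, up to an estimate on the drift which is the content of Section~\ref{s:bounds}. Appendix~\ref{s:app} collects two auxiliary lemmas.

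\paragraph*{Notation} We take $\T^d=(\R/2\pi\Z)^d$ with normalised measure, $\Z_0^d=\Z^d\setminus\{0\}$ and $\iota=\sqrt{-1}$. Vector fields are real, divergence-free and of mean zero, $u=\sum_{k\in\Z_0^d}\hat u(k)e^{\iota k\cdot x}$. The dot product on $\mathbb C^d$ is bilinear. We write $P_k$ for the orthogonal projection on $k^\perp$, and $\Pi_N$ for the projection on the modes $|k|\leqslant N$. Under $\mu$, the coordinates of $\hat u(k)$ in an orthonormal basis of $k^\perp$ are standard complex Gaussians, independent except for $\hat u(-k)=\overline{\hat u(k)}$. The norm of $L^2(\mu)$ is $\|\cdot\|$.

We fix $u_0\sim\mu$ and an independent cylindrical Wiener process $W$ on the divergence-free fields of mean zero. For a process $F$ we set
\[
\nn{F}_T=\Big(\E\sup_{t\leqslant T}|F_t|^2\Big)^{1/2},
\]
and $\int F$ stands for the process $t\mapsto\int_0^tF_s\,\dd s$. Constants in $\lesssim$ may always depend on $d$ and $\nu$. Unless otherwise stated, $0\leqslant\theta\leqslant d/2$, so that
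\[
\gamma_k:=\nu|k|^{2\theta}\lesssim|k|^d .
\]

\section{Galerkin approximations}\label{s:gal}

After eliminating the pressure, the nonlinearity $B(u)$ of~\eqref{eq:ns} is given by
\[
\widehat{B(u)}(k)=\sum_{p+q=k}\beta_{p,q}(u),\qquad \beta_{p,q}(u)=-\iota\,(k\cdot\hat u(p))\,P_k\hat u(q).
\]
We set $B^N(u)=\Pi_NB(\Pi_Nu)$.

\begin{definition}
A \emph{dispersion} is a finitely supported family $(D(k))_{k\in\Z_0^d}$, where $D(k)$ is a real symmetric operator on $k^\perp$ and $D(-k)=-D(k)$.
\end{definition}

Let $N\geqslant1$ be an integer and $D$ a dispersion supported in $\{|k|\leqslant N\}$. We denote by $u^{N,D}$ the solution, started from $\Pi_Nu_0$, of
\begin{equation}\label{eq:gal}
\dd\hat u(k)=\big[(-\gamma_k+\iota D(k))\hat u(k)+\widehat{B^N(u)}(k)\big]\dd t+\sqrt{2\gamma_k}\,\dd\hat W(k),\qquad|k|\leqslant N.
\end{equation}
The usual Galerkin approximation is $u^{N,0}$.

Let $\mathcal C$ be the set of cylinder functions $\varphi(u)=\Phi(u(f_1),\dots,u(f_n))$, where the $f_i$ are trigonometric polynomials and $\Phi$ is smooth with derivatives of polynomial growth. Let $\mathcal L_\theta$ be the generator of the linear part of~\eqref{eq:ns}, and $\mathcal N$ the number operator on $L^2(\mu)$.

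\begin{lemma}\label{lem:gal}
Eq.~\eqref{eq:gal} has a unique global strong solution, which is stationary with marginal $\Pi_N\mu$. The moments of $\sup_{t\leqslant T}\|u^{N,D}_t\|_{L^2}$ are bounded independently of $D$. If $\varphi\in\mathcal C$ depends only on $\Pi_Nu$ and $r\geqslant2$, then, uniformly in $N$ and $D$,
\begin{equation}\label{eq:ito}
\E\sup_{t\leqslant T}\Big|\int_0^t\varphi(u_s^{N,D})\,\dd s\Big|^r\lesssim_r(T^{r/2}\vee T^r)\,\big\|(r-1)^{\mathcal N/2}(1-\mathcal L_\theta)^{-1/2}\varphi\big\|^r .
\end{equation}
\end{lemma}

\begin{proof}
The vector fields $B^N(u)$ and $\iota Du$ are orthogonal to $u$ and have zero divergence in phase space. They do not appear in It\^o's formula for $\|u\|_{L^2}^2$, which gives global existence and the moment bounds. They are also antisymmetric in $L^2(\mu)$ as first order operators. Hence $\mu$ is invariant, and the time-reversed process solves~\eqref{eq:gal} with the signs of $B^N$ and $D$ changed. The proof of the It\^o trick in~\cite[Section~2]{GT} uses only these two facts.
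\end{proof}

The next proposition is the inductive step. It removes the dispersion from the modes $|k|\leqslant N$ and puts it on higher modes, almost without changing the trajectories of the former.

\begin{proposition}\label{prop:step}
Let $N,D$ be as above, $T\geqslant1$ and $\varepsilon>0$. There exist an integer $N'>N$ and a dispersion $D'$ supported in $\{N<|k|\leqslant N'\}$ with the following properties. Write $v=u^{N,D}$, $u=u^{N',D'}$ and
\[
\mathcal Q=\{(p,q)\in(\Z^d_0)^2:\ p+q\neq0,\ N<|p|\vee|q|\leqslant N'\}.
\]
\begin{enumerate}[i.]
\item $\nn{\Pi_Nu-v}_T\leqslant\varepsilon$.
\item If $(p,q)\in\mathcal Q$ and $D(p+q)=0$, then $\nn{\int\hat u(p)\otimes\hat u(q)}_T\leqslant2^{-N'}$.
\item For $|k|\leqslant N$ and every $\rho:\Z^d\to[-1,1]$,
\[
\nn{\sum_{(p,q)\in\mathcal Q,\ p+q=k}\rho(p)\rho(q)\tint\beta_{p,q}(u)}_T\leqslant1+d\nn{\tint D(k)\hat v(k)}_T .
\]
\item For $N<|k|\leqslant N'$ and $r\geqslant2$, with constants independent of $N,D,T,\varepsilon$,
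\[
\nn{\hat u(k)}_T\lesssim_r(T|k|^d)^{1/r},\qquad\nn{\tint D'(k)\hat u(k)}_T\lesssim T|k|^{d+1}.
\]
\end{enumerate}
\end{proposition}

The proof occupies Sections~\ref{s:pairs} and~\ref{s:bounds}.

\section{The cylinder martingale problem}\label{sec:cyl}\label{s:cyl}

For $\varphi\in\mathcal C$ set
\[
\mathcal L^m\varphi=\mathcal L_\theta\varphi+\sum_i\partial_i\Phi\,\langle B^m(u),f_i\rangle,\qquad
\mathcal E(\varphi)=2\nu\Big\|\sum_i\partial_i\Phi\,A^{\theta/2}f_i\Big\|_{L^2(\T^d)}^2 .
\]

\begin{definition}\label{def:energy}
Let $\eta\in L^2(\mu)$ be a probability density. A process $u$ with paths in $C(\R_+;\mathcal S')$ and initial law $\eta\,\dd\mu$ is an \emph{energy solution} of~\eqref{eq:ns} if, for all $\varphi\in\mathcal C$ and $T>0$:
\begin{enumerate}[i.]
\item $\sup_{t\leqslant T}\E|\varphi(u_t)|\lesssim_T\|\varphi\|$;
\item for all $r\geqslant1$,
\[
\E\sup_{t\leqslant T}\Big|\int_0^t\varphi(u_s)\dd s\Big|^r\lesssim_r(T^{r/2}\vee T^r)\|(2r-1)^{\mathcal N/2}(1-\mathcal L_\theta)^{-1/2}\varphi\|^r;
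\]
\item the processes $\int\mathcal L^m\varphi(u)$ converge in probability in $C([0,T])$ as $m\to\infty$, and
\[
\varphi(u_t)-\varphi(u_0)-\lim_{m\to\infty}\int_0^t\mathcal L^m\varphi(u_s)\,\dd s
\]
is a continuous martingale with quadratic variation $\int\mathcal E(\varphi)(u)$.
\end{enumerate}
\end{definition}

For $\nu>0$ and $\theta>d/2$ this is the cylinder martingale problem of~\cite{GT}. Indeed, $\mathcal L^m\varphi$ then converges in the norm $\|(1-\mathcal L_\theta)^{-1/2}\cdot\|$, so the convergence in~iii follows from~ii. The same bound lets one pass from trigonometric polynomials to smooth $f_i$. For $\theta\leqslant d/2$ this norm diverges, and the convergence in~iii becomes a requirement on the solution.

We also want~\eqref{eq:ns} to hold in a sense which does not single out the Galerkin cut-off. A \emph{regularisation} is a sequence of even, rapidly decreasing Fourier multipliers $\rho_m:\Z^d\to[-1,1]$ which converge pointwise to~$1$. Galerkin projections and the usual even mollifiers are examples.

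\begin{theorem}\label{thm:exist}
Let $d\geqslant2$, $\nu\geqslant0$ and $0\leqslant\theta\leqslant d/2$. Fix an integer $N\geqslant1$, a dispersion $D$ supported in $\{|k|\leqslant N\}$, $T\geqslant1$ and $\varepsilon\in(0,1)$. There exists a process $u$ starting from $u_0$, adapted to the filtration generated by $u_0$ and $W$, with the following properties.
\begin{enumerate}[i.]
\item It is a stationary Markov process with marginal $\mu$, and its paths are in $C(\R_+;H^{-s})$ for all $s>d/2$.
\item There is a process $\mathcal A$ such that, for every regularisation and every $T'>0$,
\[
\tint B(\rho_mu)\longrightarrow\mathcal A\qquad\text{in }L^2\big(\Omega;C([0,T'];H^{-2d-2})\big),
\]
and
\begin{equation}\label{eq:weak}
u_t=u_0-\nu\int_0^tA^\theta u_s\,\dd s+\mathcal A_t+\sqrt{2\nu}\,A^{\theta/2}W_t .
\end{equation}
\item For every probability density $\eta\in L^2(\mu)$, $u$ is an energy solution under the measure $\eta(u_0)\,\dd\mathbb P$.
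\item $\nn{\Pi_Nu-u^{N,D}}_T\leqslant\varepsilon$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Step 1: the limit process.} Set $(N_0,D_0)=(N,D)$ and $T_n=T+n$. Define $(N_{n+1},D_{n+1})$ by applying Proposition~\ref{prop:step} to $(N_n,D_n)$, with horizon $T_n$ and tolerance $\varepsilon2^{-n-1}8^{-N_n}$. Write $u^n=u^{N_n,D_n}$, and let $S_n=\{N_{n-1}<|k|\leqslant N_n\}$ with $N_{-1}=0$. The dispersion $D_n$ is supported in $S_n$.

By Proposition~\ref{prop:step}.i, each Fourier mode of $u^n$ converges, locally uniformly in time, to that of an adapted process $u$, and
\begin{equation}\label{eq:close}
\nn{\Pi_{N_n}u-u^n}_{T_n}\leqslant\varepsilon8^{-N_n}.
\end{equation}
This proves~iv, and shows that $u_t\sim\mu$ for all $t$.

Fix $T'$, and $n_0\geqslant1$ with $T_{n_0-1}\geqslant T'$. From now on constants may depend on $T$ and $T'$. For $k\in S_n$ we have $n\leqslant|k|$, hence $T_n\lesssim|k|$. Proposition~\ref{prop:step}.iv and~\eqref{eq:close} then give $\nn{\hat u(k)}_{T'}\lesssim_r|k|^{(d+1)/r}$ for all $r\geqslant2$ and $k\in S_n$, $n\geqslant n_0$. So the paths of $u$ are in $C(\R_+;H^{-s})$ for all $s>d/2$.

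We interpolate~\eqref{eq:close} with the Gaussian bounds in $L^8(\Omega)$. For $n\geqslant n_0$, $t\leqslant T'$ and $|p|\leqslant N_n$, this gives $\|\hat u_t(p)-\hat u_t^n(p)\|_{L^4(\Omega)}\lesssim2^{-N_n}$. Therefore
\begin{equation}\label{eq:prod}
\nn{\tint\hat u(p)\otimes\hat u(q)-\tint\hat u^n(p)\otimes\hat u^n(q)}_{T'}\lesssim2^{-N_n},\qquad|p|,|q|\leqslant N_n .
\end{equation}

\textbf{Step 2: the equation for each mode.} By~\eqref{eq:prod} and Proposition~\ref{prop:step}.ii,
\begin{equation}\label{eq:small}
\nn{\tint\hat u(p)\otimes\hat u(q)}_{T'}\lesssim2^{-N_n}\quad\text{if }\ n\geqslant n_0,\ \ N_{n-1}<|p|\vee|q|\leqslant N_n,\ \ 0\neq p+q\notin S_{n-1}.
\end{equation}
For a fixed $k$, this covers all but finitely many pairs with $p+q=k$. Hence
\begin{equation}\label{eq:abs}
\nn{\tint\beta_{p,k-p}(u)}_{T'}\lesssim_k2^{-|p|},
\end{equation}
and the series $\hat{\mathcal A}(k):=\sum_{p+q=k}\int\beta_{p,q}(u)$ converges absolutely. By dominated convergence, the $k$-th mode of $\int B(\rho_mu)$ tends to $\hat{\mathcal A}(k)$ in the norm $\nn{\cdot}_{T'}$, for every regularisation.

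For large $n$ we have $|k|\leqslant N_n$ and $D_n(k)=0$, so the equation for $\hat u^n(k)$ contains no dispersion. By~\eqref{eq:prod}, we can replace $u^n$ by $u$ in its nonlinear term at a cost $\lesssim|k|N_n^d2^{-N_n}$. Letting $n\to\infty$ gives the $k$-th component of~\eqref{eq:weak}.

\textbf{Step 3: summing over the modes.} We claim that, uniformly in $m$,
\begin{equation}\label{eq:poly}
\nn{\sum_{p+q=k}\rho_m(p)\rho_m(q)\tint\beta_{p,q}(u)}_{T'}\lesssim|k|^{d+2}.
\end{equation}
By~\eqref{eq:abs} it suffices to consider $k\in S_n$ with $n\geqslant n_0$. Split the sum according to the index $j$ for which $N_{j-1}<|p|\vee|q|\leqslant N_j$.

The terms with $j<n$ have $|p|<|k|$. There are $O(|k|^d)$ of them, each of size $O(|k|)$. By~\eqref{eq:small}, the terms with $j=n$ or $j\geqslant n+2$ contribute at most a constant times $|k|\sum_jN_j^d2^{-N_j}\lesssim|k|$. In the terms with $j=n+1$ we replace $u$ by $u^{n+1}$, at a cost $O(|k|)$ by~\eqref{eq:prod}. Proposition~\ref{prop:step}.iii bounds what remains by
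\[
1+d\nn{\tint D_n(k)\hat u^n(k)}_{T_n}\leqslant1+2d\nn{\tint D_n(k)\hat u^n(k)}_{T_{n-1}}\lesssim T_{n-1}|k|^{d+1}\lesssim|k|^{d+2}.
\]
Here we used stationarity with $T_n\leqslant2T_{n-1}$, and then Proposition~\ref{prop:step}.iv. This proves~\eqref{eq:poly}. Since $\sum_k|k|^{-2(2d+2)}|k|^{2(d+2)}<\infty$, dominated convergence in $k$ gives~ii.

\textbf{Step 4: the martingale problem.} Estimate~\eqref{eq:ito} passes to the limit by Fatou's lemma. Conditions i and~ii of Definition~\ref{def:energy} follow under $\eta(u_0)\dd\mathbb P$ by the Cauchy--Schwarz inequality.

Next, the $C^{7/8}([0,T'])$ norm of $\int\beta_{p,k-p}(u)$ is controlled by the $L^8$ norm in time of the integrand. Its moments are thus bounded uniformly in $p$. Interpolating with~\eqref{eq:abs},
\[
\E\big\|\tint\beta_{p,k-p}(u)\big\|_{C^{3/4}([0,T'])}\lesssim_k2^{-|p|/7}.
\]
So $\mathcal A^m:=\int B^m(u)$ converges to $\mathcal A$ in $C^{3/4}$, almost surely and in each mode. By~\eqref{eq:weak}, each mode of $u$ belongs to $C^{1/3}$.

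Let $\varphi\in\mathcal C$. Apply It\^o's formula to $\varphi(u-\mathcal A+\mathcal A^m)$, a function of finitely many semimartingales, and let $m\to\infty$. The Young integral is continuous on $C^{1/3}\times C^{3/4}$, and we obtain
\[
\varphi(u_t)-\varphi(u_0)=\int_0^t\mathcal L_\theta\varphi(u_s)\,\dd s+\sum_i\int_0^t\partial_i\Phi\,\dd\mathcal A_s(f_i)+\sqrt{2\nu}\sum_i\int_0^t\partial_i\Phi\,\dd W_s(A^{\theta/2}f_i).
\]
By the same continuity, the first two terms on the right add up to the almost sure uniform limit of $\int\mathcal L^m\varphi(u)$. The last term is a martingale with the required quadratic variation. This remains true under $\eta(u_0)\dd\mathbb P$, because $W$ is independent of $u_0$. Thus iii holds.

\textbf{Step 5: the Markov property.} Write $u^n_t=\Psi^n_t(u_0,W)$, $u_t=\Psi_t(u_0,W)$ and $W^s=W_{s+\cdot}-W_s$. We have $u^n_{s+t}=\Psi^n_t(u^n_s,W^s)$. The pairs $(u^n_s,W^s)$ and $(u_s,W^s)$ have the laws of $(\Pi_{N_n}u_0,W)$ and $(u_0,W)$.

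Fix a mode, and $m$ large. By~\eqref{eq:close}, replacing $\Psi^n_t$ by $\Psi^m_t$ in this identity causes an error $O(8^{-N_m})$ in $L^2(\Omega)$, uniformly in $n\geqslant m$. The map $\Psi^m_t$ is continuous in the initial condition, so we can let $n\to\infty$ and then $m\to\infty$. The result is
\begin{equation}\label{eq:cocycle}
u_{s+t}=\Psi_t(u_s,W^s)\qquad\text{almost surely}.
\end{equation}
This gives stationarity and the Markov property, and completes the proof of~i.
\end{proof}

\begin{remark}
The modes of $u$ oscillate in time with frequencies that grow extremely fast with $|k|$. Each mode is H\"older continuous, but we make no such claim for $u$ in any $H^{-s}$. This is why the functions in $\mathcal C$ are built from trigonometric polynomials. Eq.~\eqref{eq:weak} itself holds against all smooth test functions.
\end{remark}

\section{Non-uniqueness of solutions}\label{s:nonu}

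\begin{theorem}\label{thm:nonunique}
Let $d\geqslant2$, $\nu\geqslant0$ and $0\leqslant\theta\leqslant d/2$. For every probability density $\eta\in L^2(\mu)$, eq.~\eqref{eq:ns} has infinitely many energy solutions with initial law $\eta\,\dd\mu$ and pairwise different laws. They can all be taken from Theorem~\ref{thm:exist}. In particular, for $\eta=1$ they are stationary.
\end{theorem}

\begin{proof}
Take $N=T=1$ and $k=(1,0,\dots,0)$. Let $D(\pm k)=\pm\lambda P_k$ with $\lambda\in\R$, and $D=0$ elsewhere. The sum of two unit vectors of $\Z^d$ is never a unit vector, so $B^1=0$ and $v=u^{1,D}$ solves a linear equation. Writing $\E_\eta$ for the expectation under $\eta(u_0)\dd\mathbb P$, we find
\[
\E_\eta\big[\hat v_1(k)\cdot\overline{\hat u_0(k)}\big]=e^{\iota\lambda-\nu}\,\E_\eta|\hat u_0(k)|^2,\qquad0<\E_\eta|\hat u_0(k)|^2<\infty .
\]
Let $u$ be given by Theorem~\ref{thm:exist}. As in Step~1 of its proof, $\|\hat u_1(k)-\hat v_1(k)\|_{L^4(\Omega)}\lesssim\varepsilon^{1/3}$. Replacing $v$ by $u$ therefore changes the correlation above by $O(\|\eta\|\varepsilon^{1/3})$. Given $J$, take $\lambda=2\pi j/J$ for $j=1,\dots,J$, and $\varepsilon$ small. This produces $J$ different laws.
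\end{proof}

For $\nu>0$ and $\theta>d/2$, the martingale problem has exactly one solution in law for each initial density $\eta\in L^2(\mu)$, by~\cite{GT} for $d=2$ and by~\cite{JP} for $d\geqslant3$. Together with Theorem~\ref{thm:nonunique}, this gives the following.

\begin{corollary}
Let $\nu>0$ and $d\geqslant2$. Energy solutions of~\eqref{eq:ns} exist for every $\theta\geqslant0$. They are unique in law if and only if $\theta>d/2$.
\end{corollary}

The scaling-critical exponent of~\eqref{eq:ns} is $(d+2)/4$. For $d\geqslant3$, uniqueness thus fails even in part of the subcritical range.

When $\nu=0$ there is no noise, and~\eqref{eq:cocycle} is a semigroup property.

\begin{corollary}
In every dimension $d\geqslant2$ there are infinitely many families $(\Psi_t)_{t\geqslant0}$ of $\mu$-preserving measurable maps such that $\Psi_{t+s}=\Psi_t\circ\Psi_s$ $\mu$-almost everywhere for all $s,t\geqslant 0$, and $u_t=\Psi_t(u_0)$ solves the Euler equations in the sense of Theorem~\ref{thm:exist}.ii.
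\end{corollary}

\section{Resonant pairs}\label{s:pairs}

We turn to Proposition~\ref{prop:step}. In this section and the next, $N$, $D$ and $T$ are fixed. The construction has three parameters, $\delta\in(0,1/2)$, $K\geqslant1$ and $\Lambda\geqslant1$. The last one is chosen after the other two.

\subsection{Choice of the pairs}

Pick one vector from each couple $\pm k$ with $|k|\leqslant N$, and an orthonormal eigenbasis of $D(k)$. To each eigenvector $c$ with eigenvalue $\lambda\neq0$ we attach a finite set $\mathcal P$ of wave vectors, called a \emph{group}, as follows.

Let $e_\pm=(c\pm k/|k|)/\sqrt2$. These are two orthogonal unit vectors. Consider the vectors
\begin{equation}\label{eq:cone}
p\in(2N+1)\Z^d,\qquad|p|\geqslant2N/\delta,\qquad\big|p/|p|-e_-\big|\leqslant\delta .
\end{equation}
For each of them set
\[
q=k-p,\qquad a=\frac{P_pe_+}{|P_pe_+|},\qquad b=\frac{P_qe_+}{|P_qe_+|},\qquad\Delta_p=-\operatorname{sgn}(\lambda)\,K|p|^d .
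\]
The sum of $|p|^{-d}$ over~\eqref{eq:cone} diverges, and $|k|^2/|\Delta_p|\leqslant1/K$. So we can choose a finite set $\mathcal P$ of such $p$, beyond any prescribed radius, with
\begin{equation}\label{eq:tune}
|\lambda|\leqslant\sum_{p\in\mathcal P}\frac{|k|^2}{|\Delta_p|}\leqslant|\lambda|+\frac1K .
\end{equation}
We call $(p,q)$, $p\in\mathcal P$, a \emph{selected pair}.

Within a group, the vectors $\pm p,\pm q$ are all distinct. Indeed, $0,k,-k$ are distinct modulo $2N+1$, and the cone in~\eqref{eq:cone} contains no two opposite vectors. Choosing the groups one after the other in disjoint shells, we make these vectors distinct across groups as well. They all have length greater than $N$. Let $N'>N$ be an integer larger than all their lengths.

To a selected pair we associate the amplitudes $X_p=a\cdot\hat u(p)$ and $Y_p=b\cdot\hat u(q)$, and the vectors
\[
g_p=P_k\big[(k\cdot a)b+(k\cdot b)a\big],\qquad g_p'=P_k\big[(a\cdot b)p+(k\cdot b)a\big],\qquad g_p''=P_k\big[(a\cdot b)q+(k\cdot a)b\big].
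\]
We have $P_k(p+q)=0$, $|a-e_+|+|b-e_+|\lesssim\delta$ and $2(k\cdot e_+)P_ke_+=|k|c$. Hence
\begin{equation}\label{eq:g}
g_p'+g_p''=g_p,\qquad\big|g_p-|k|c\big|\lesssim\delta|k|,\qquad|g'_p|+|g''_p|\lesssim|p| .
\end{equation}
The first identity expresses the conservation of energy within the triad $(k,p,q)$.

\subsection{The new dispersion}

For every wave vector $\ell$ with $|\ell|\leqslant N'$, fix an orthonormal basis of $\ell^\perp$, the same for $\pm\ell$. For a selected pair, we require the bases at $p$ and $q$ to contain $a$ and $b$ respectively. A \emph{mode} is a couple $\kappa=(\ell,e)$, with $e$ in the basis at $\ell$. Its amplitude is $u_\kappa=e\cdot\hat u(\ell)$, and its conjugate is $\bar\kappa=(-\ell,e)$. The mode is \emph{low} if $|\ell|\leqslant N$, and \emph{high} otherwise.

We give each mode an integer \emph{weight} $\omega_\kappa$, with $\omega_{\bar\kappa}=-\omega_\kappa$:
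\begin{itemize}
\item low modes have weight $0$;
\item the modes $(p,a)$ and $(q,b)$ of a selected pair have weights $4^j$ and $-4^j$;
\item each remaining couple $\{\kappa,\bar\kappa\}$ of high modes has weights $\pm4^j$.
\end{itemize}
A different exponent $j\geqslant0$ is used for each selected pair and each remaining couple.

The dispersion $D'$ is diagonal in these bases. Its eigenvalue on $\kappa$ is $\Lambda\omega_\kappa$, except that we add $\pm\Delta_p$ on the modes $(\pm p,a)$ of the selected pairs. Thus all high modes rotate fast, while the product $X_pY_p$ rotates with the frequency $\Delta_p$. From now on $u=u^{N',D'}$.

The weight of a monomial in the $u_\kappa$ is the sum of the weights of its factors. A polynomial is \emph{fast} if all its monomials have non-zero weight. We write $O(\Lambda^{-1})$ for bounds whose constant may depend on everything except $\Lambda$.

\begin{lemma}\label{lem:fast}
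If $F$ is a fast polynomial which does not depend on $\Lambda$, then $\nn{\int F(u)}_T=O(\Lambda^{-1})$.
\end{lemma}

\begin{proof}
We may assume that $F$ is a monomial of weight $\omega\neq0$. By It\^o's formula,
\[
\iota\Lambda\omega\int_0^tF(u_s)\,\dd s=F(u_t)-F(u_0)-\int_0^tG(u_s)\,\dd s-M_t .
\]
Here $G$ and the density of the quadratic variation of the martingale $M$ are polynomials independent of $\Lambda$. The right-hand side is bounded in $\nn{\cdot}_T$ uniformly in $\Lambda$, by Lemma~\ref{lem:gal}.
\end{proof}

We now list the interactions which are not fast. Let $B_\kappa$ be the component of $B^{N'}(u)$ on the mode $\kappa$, and let $B_\kappa^{\mathrm{res}}$ be the sum of its monomials of weight $\omega_\kappa$.

\begin{lemma}\label{lem:res}
\begin{enumerate}[i.]
\item For $(p,q)\in\mathcal Q$, the product $\hat u(p)\otimes\hat u(q)$ is fast unless $(p,q)$ is a selected pair, up to order and to a common sign. For a selected pair, $\beta_{p,q}+\beta_{q,p}$ equals $-\iota g_pX_pY_p$ plus a fast polynomial.
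\item For a selected pair,
\[
B^{\mathrm{res}}_{(p,a)}=-\iota\,(g_p'\cdot\hat u(k))\,\overline{Y_p},\qquad B^{\mathrm{res}}_{(q,b)}=-\iota\,(g''_p\cdot\hat u(k))\,\overline{X_p}.
\]
The conjugate modes satisfy the conjugate formulas, and $B_\kappa^{\mathrm{res}}=0$ for all other high modes.
\end{enumerate}
\end{lemma}

\begin{proof}
Two modes which are not both low have total weight zero only if they are conjugate, or form a selected pair, or form the conjugate of one. The first case is excluded by $p+q\neq0$. The coefficient of $X_pY_p$ is read off from the definition of $\beta$. This proves~i.

For~ii, let $\kappa$ be high and let $u_{\kappa_1}u_{\kappa_2}$ be a monomial of $B^{\mathrm{res}}_\kappa$. The equation $\pm4^i\pm4^j=\pm4^l$ has no solution. So one factor is low, and the other has the same weight as $\kappa$. The latter is not $\kappa$ itself, since wave vectors are non-zero. This is possible only if $\kappa$ or $\bar\kappa$ belongs to a selected pair.

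For $\kappa=(p,a)$, the high factor must be $(-q,b)$, and the low one then has wave vector $k$. The corresponding part of $a\cdot(\beta_{k,-q}+\beta_{-q,k})$ is
\[
-\iota\big[(p\cdot\hat u(k))(a\cdot b)+(p\cdot b)(a\cdot\hat u(k))\big]\overline{Y_p}.
\]
Since $p\cdot b=k\cdot b$, this is the first formula. The second is symmetric.
\end{proof}

The following estimate says that a group acts on its low mode as a rotation. It is proved in Section~\ref{s:bounds}.

\begin{lemma}\label{lem:drift}
Let $\mathcal P$ be the group attached to $(k,c,\lambda)$. For $w\in[-1,1]^{\mathcal P}$ set $\lambda_w=-\sum_{p\in\mathcal P}w_p|k|^2/\Delta_p$. Then, uniformly in $w$,
\[
\nn{-\iota\sum_{p\in\mathcal P}w_pg_p\tint X_pY_p-\iota\lambda_w\,c\tint c\cdot\hat u(k)}_T\leqslant C(\delta+K^{-1/2})+O(\Lambda^{-1}),
\]
where $C$ depends only on $d,\nu,N,D,T$.
\end{lemma}

By~\eqref{eq:tune} and the sign of $\Delta_p$, we have $|\lambda_w|\leqslant|\lambda|+1/K$ for all $w$, and $|\lambda_w-\lambda|\leqslant1/K$ for $w\equiv1$.

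\subsection{Proof of Proposition~\ref{prop:step}}

By Lemma~\ref{lem:res}.i, for each chosen $k$ with $|k|\leqslant N$, the $k$-th mode of $B^{N'}(u)-B^N(u)$ is the sum of $-\iota g_pX_pY_p$ over the groups attached to $k$, plus a fast polynomial. We apply Lemma~\ref{lem:fast}, and Lemma~\ref{lem:drift} with $w\equiv1$, and sum over the eigenvectors of $D(k)$. This shows that
\[
R:=\tint\big(\Pi_NB^{N'}(u)-B^N(u)-\iota D\Pi_Nu\big)\qquad\text{satisfies}\qquad\nn{R}_T\leqslant C(\delta+K^{-1/2})+O(\Lambda^{-1}).
\]
As $D'$ vanishes on the low modes, $\Pi_Nu$ solves the integrated form of the equation~\eqref{eq:gal} for $v$, with the additional term $R$. We first choose $\delta$ small and $K$ large, which fixes the groups and $N'$. Then we choose $\Lambda$ large. By Lemma~\ref{lem:stab}, $\nn{\Pi_Nu-v}_T$ is as small as we wish. This proves~i.

The sum of a selected pair lies in the support of $D$. So ii follows from Lemmas~\ref{lem:res}.i and~\ref{lem:fast}, for $\Lambda$ large.

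For~iii we may assume, by conjugation, that $k$ is one of the chosen vectors. Use Lemma~\ref{lem:drift} with $w_p=\rho(p)\rho(q)$. Up to an arbitrarily small error, uniform in $\rho$, the left-hand side of~iii is at most the sum of $|\lambda|\nn{\int c\cdot\hat u(k)}_T$ over the groups attached to $k$. There are at most $d-1$ of them. Replacing $u$ by $v$ causes another arbitrarily small error. Finally $\lambda\,c\cdot\hat v(k)=c\cdot D(k)\hat v(k)$, and iii follows.

For~iv, let $\kappa=(\ell,e)$ be a high mode and $F=|u_\kappa|^2$. The dispersion does not appear in It\^o's formula for $F$. The drift is
\[
G=2\gamma_\ell(1-F)+2\operatorname{Re}(\bar u_\kappa B^{\mathrm{res}}_\kappa)
\]
plus a fast polynomial. By Lemma~\ref{lem:res}.ii and~\eqref{eq:g}, we have $\|G\|\lesssim|\ell|^d$. The quadratic variation has density $4\gamma_\ell F$. Lemma~\ref{lem:sup} with $h=|\ell|^{-d}$ gives
\[
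\nn{F(u)}_T\lesssim_r(T|\ell|^d)^{1/r}+O(\Lambda^{-1}),
\]
where the last term does not depend on $r$. This implies the first bound for $\Lambda$ large.

For the second bound, solve the integrated equation for $\hat u(k)$, $N<|k|\leqslant N'$, for the term $\int D'(k)\hat u(k)$. The terms $\hat u_t(k)-\hat u_0(k)$, $\gamma_k\int\hat u(k)$ and $\sqrt{2\gamma_k}\hat W(k)$ are $O(T|k|^d)$ in $\nn{\cdot}_T$. In the nonlinearity, the pairs in $\mathcal Q$ are fast, because $D(k)=0$. The other pairs have $|p|\leqslant N<|k|$, and together they contribute $O(T|k|^{d+1})$. This completes the proof.\qed

\section{Bounds on the drift}\label{s:bounds}

\begin{proof}[Proof of Lemma~\ref{lem:drift}]
In this proof, constants in $\lesssim$ may depend on $N$, $D$ and $T$, but not on $\delta$, $K$, $\Lambda$ or $w$. Sums run over $p\in\mathcal P$. By~\eqref{eq:tune},
\begin{equation}\label{eq:sums}
\sum\frac1{|\Delta_p|}\lesssim1,\qquad\sum\frac{|p|^d}{\Delta_p^2}=\frac1K\sum\frac1{|\Delta_p|}\lesssim\frac1K .
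\end{equation}

Let $\sigma_p=\gamma_p+\gamma_q-\iota\Delta_p$, so that $|\sigma_p|\geqslant|\Delta_p|$. The amplitudes $X_p$ and $Y_p$ have opposite weights and are driven by independent noises. It\^o's formula and Lemma~\ref{lem:res}.ii give
\[
\dd(X_pY_p)=-\sigma_pX_pY_p\,\dd t-\iota\big(|Y_p|^2g_p'+|X_p|^2g_p''\big)\cdot\hat u(k)\,\dd t+F_p\,\dd t+\dd M_p .
\]
Here $F_p$ is a fast polynomial independent of $\Lambda$. The martingales $M_p$ are mutually orthogonal, with $\dd\langle M_p,\bar M_p\rangle=2(\gamma_p|Y_p|^2+\gamma_q|X_p|^2)\dd t$.

Introduce
\[
\chi=\sum\frac{\iota w_pg_p}{\sigma_p}X_pY_p,\qquad M=\sum\frac{\iota w_pg_p}{\sigma_p}M_p,\qquad\Gamma=\sum\frac{w_p}{\sigma_p}\,g_p\otimes g_p,
\]
and
\[
Z=\sum\frac{w_pg_p}{\sigma_p}\Big[\big((|Y_p|^2-1)g_p'+(|X_p|^2-1)g_p''\big)\cdot\hat u(k)\Big].
\]
Using $g_p'+g_p''=g_p$, we arrive at
\begin{equation}\label{eq:nf}
\chi_t-\chi_0=\int_0^t\Big(-\iota\sum w_pg_pX_pY_p+\Gamma\hat u(k)+Z\Big)\dd s+M_t+R_t ,
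\end{equation}
where $\nn{R}_T=O(\Lambda^{-1})$, uniformly in $w$, by Lemma~\ref{lem:fast}. It remains to show that $-\Gamma$ is close to $\iota\lambda_w\,c\otimes c$, and that $Z$, $M$ and $\chi$ are small.

\emph{The frequency shift.} Since $\gamma_p+\gamma_q\lesssim|p|^d$, we have $|\sigma_p^{-1}-\iota/\Delta_p|\lesssim|p|^d/\Delta_p^2$. By~\eqref{eq:g} and~\eqref{eq:sums},
\[
|\Gamma+\iota\lambda_w\,c\otimes c|\lesssim\delta+K^{-1}.
\]

\emph{The fluctuations.} At each fixed time $u$ has law $\Pi_{N'}\mu$. The variables $|X_p|^2-1$ and $|Y_p|^2-1$ are therefore centred, mutually independent, and independent of $\hat u(k)$. Using~\eqref{eq:g}, $d\geqslant2$ and~\eqref{eq:sums},
\[
\|Z\|^2\lesssim\sum\frac{|p|^2}{\Delta_p^2}\lesssim\frac1K ,
\]
so $\nn{\int Z}_T\lesssim K^{-1/2}$. By Doob's inequality and~\eqref{eq:sums},
\[
\nn{M}_T^2\lesssim\sum\frac{\gamma_p+\gamma_q}{\Delta_p^2}\lesssim\frac1K .
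\]

\emph{The boundary term.} Write $\chi=\sum_{j\geqslant0}\chi^j$, where $\chi^j$ contains the terms with $2^j\leqslant|p|<2^{j+1}$. Set $L=2^{jd}$. There are $O(L)$ such terms, and for them $|\Delta_p|\simeq KL$. By independence,
\[
\|\chi^j\|\lesssim K^{-1}L^{-1/2}.
\]
The process $\chi^j$ satisfies~\eqref{eq:nf} with all sums restricted to its block. Let $G^j$ be the integrand in that identity, and $Q^j$ the density of the quadratic variation of its martingale. The products $X_pY_p$ are orthonormal in $L^2(\mu)$, and the terms with $\Gamma$ and $Z$ are $O(1)$ by the bounds above. Hence
\[
\|G^j\|\lesssim L^{1/2},\qquad\|Q^j\|\lesssim L\cdot\frac{L}{(KL)^2}=K^{-2}.
\]
We apply Lemma~\ref{lem:sup} with $r=4$ and $h=(KL)^{-1}$, and obtain
\[
\nn{\chi^j}_T\lesssim(KL)^{1/4}K^{-1}L^{-1/2}+O(\Lambda^{-1})=K^{-3/4}2^{-jd/4}+O(\Lambda^{-1}).
\]
Only finitely many blocks are non-empty, and their number does not depend on $\Lambda$. Therefore $\nn{\chi}_T\lesssim K^{-3/4}+O(\Lambda^{-1})$.

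Inserting these estimates in~\eqref{eq:nf} proves the lemma.
\end{proof}

\appendix
\section{Some auxiliary results}\label{s:app}

\begin{lemma}\label{lem:sup}
Let $u=u^{N,D}$, and let $F,G,Q$ be polynomials of degree at most four. Suppose that
\[
F(u_t)=F(u_0)+\int_0^tG(u_s)\,\dd s+M_t+R_t,
\]
where $M$ is a continuous martingale whose quadratic variation has trace $\int Q(u)$. Then, for $T\geqslant1$, $h\in(0,1]$ and $r\geqslant2$, uniformly in $N$ and $D$,
\[
\nn{F(u)}_T\leqslant C_r(T/h)^{1/r}\big(\|F\|+h\|G\|+(h\|Q\|)^{1/2}\big)+2\nn{R}_T .
\]
\end{lemma}

\begin{proof}
Divide $[0,T]$ into at most $2T/h$ intervals $I_j$ of length at most $h$, with left endpoints $t_j$. On $I_j$ we have $|F(u_t)|\leqslant\zeta_j+2\sup_{[0,T]}|R|$, where
\[
\zeta_j=|F(u_{t_j})|+\int_{I_j}|G(u_s)|\,\dd s+\sup_{t\in I_j}|M_t-M_{t_j}| .
\]
Stationarity, the Burkholder--Davis--Gundy inequality and Gaussian hypercontractivity give
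\[
\|\zeta_j\|_{L^r(\Omega)}\lesssim_r\|F\|+h\|G\|+(h\|Q\|)^{1/2}.
\]
We conclude with $\max_j\zeta_j\leqslant(\sum_j\zeta_j^r)^{1/r}$.
\end{proof}

\begin{lemma}\label{lem:stab}
Fix $N,D,T$ and $\varepsilon>0$. There exists $\varepsilon'>0$ with the following property. Let $y$ be a continuous process with $y_t\sim\Pi_N\mu$ for all $t$. Suppose that it solves the integrated form of~\eqref{eq:gal}, with initial condition $\Pi_Nu_0$ and an additional term $R$ satisfying $\nn{R}_T\leqslant\varepsilon'$. Then $\nn{y-u^{N,D}}_T\leqslant\varepsilon$.
\end{lemma}

\begin{proof}
Let $v=u^{N,D}$, let $f$ be the polynomial drift of~\eqref{eq:gal}, and set $z=y-v-R$. Then
\[
z_t=\int_0^t\big(f(v_s+z_s+R_s)-f(v_s)\big)\dd s .
\]
Consider the event where $|v|\leqslant L$ and $|R|\leqslant\sqrt{\varepsilon'}$ on $[0,T]$. If $\varepsilon'$ is small in terms of $L$, Gronwall's inequality gives $|z|\leqslant C_L\sqrt{\varepsilon'}$ on this event. Hence $\sup_{[0,T]}|z|\to0$ in probability as $\varepsilon'\to0$, uniformly in $y$. Moreover,
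\[
\sup_{[0,T]}|z|\leqslant\int_0^T\big(|f(y_s)|+|f(v_s)|\big)\dd s,
\]
and the right-hand side is bounded in $L^4(\Omega)$ because the marginals are Gaussian. So the convergence holds in $L^2(\Omega)$.
\end{proof}

\end{document}
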